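\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ol}{\overline}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title{Maximal regularity and smooth free boundaries for the\\ porous medium equation with fractional pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove regularity of the free boundary for the Caffarelli--V\'azquez equation $\partial_tu=\dv(u\nabla(-\Delta)^{-s}u)$, for all $0<s<1$ and all dimensions $n\ge2$. Suppose that $u_0^{1/(1-s)}$ is smooth up to the boundary of its support and vanishes there exactly to first order. Then the weak solution is unique and keeps this form on a time interval, where its free boundary is a $C^\infty$ hypersurface of space-time. For data close to a Barenblatt profile this holds for all times, and the rescaled free boundary converges to a sphere in $C^\infty$. The proofs rest on a maximal regularity theorem for the linearized operator, which is nonlocal and degenerates at the boundary. It is obtained from an explicit half-space model by freezing coefficients, scaling and patching.
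\end{abstract}

\noindent{\bf Key words:} Fractional porous medium equation; free boundary; maximal regularity; even pseudodifferential operator; degenerate operator; Barenblatt profile.\\
{\bf MSC (2020):} Primary: 35R35, 35R11. Secondary: 35K65, 35S15, 35B65, 76S05.

\section{Introduction}

The subject of this paper is the porous medium equation with fractional pressure in dimension $n\ge2$,
\begin{equation}\label{eq:1.1}
\begin{split}
\partial_tu&=\dv(u\nabla p),\quad p=(-\Delta)^{-s}u\quad\text{on }\R^n\times(0,t_*),\\
u|_{t=0}&=u_0\ge0 ,
\end{split}
\end{equation}
where $0<s<1$. Throughout we put $a=1-s$, so that $p=k*u$ with $k(x)=c_{n,s}|x|^{2-2a-n}$.

Caffarelli and V\'azquez \cite{CV11a} constructed weak solutions of \eqref{eq:1.1} and showed that compact supports stay compact. So there is a free boundary $\partial\{u>0\}$. It is explicit for the Barenblatt solutions \cite{CV11b,BIK15},
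\begin{equation}\label{eq:1.2}
(1+t)^{-n\beta}\,U_*\big(x/(1+t)^{\beta}\big)_+^a,\qquad U_*(x)=c_*(R^2-|x|^2),\quad\beta=\tfrac1{n+2a},
\end{equation}
where $c_*>0$ depends on $n,s$, and $R$ is determined by the mass. The regularity of the free boundary of other solutions, and uniqueness for $n\ge2$, have been open problems since the model was introduced, cf.\ \cite{V12}. For the classical porous medium equation, Daskalopoulos and Hamilton \cite{DH98} and Koch \cite{K99} showed that smooth nondegenerate free boundaries persist. We prove the corresponding result for \eqref{eq:1.1}.

Call $U$ a \emph{smooth profile} on $\Omega$ if $\Omega$ is a bounded open set with $C^\infty$ boundary, $U\in C^\infty(\ol\Omega)$, $U>0$ in $\Omega$, and $U=0$, $\nabla U\ne0$ on $\partial\Omega$. We extend $U^a$ by zero. A \emph{smooth solution} is a distributional solution $u=U^a$ of \eqref{eq:1.1} such that each $U(\cdot,t)$ is a smooth profile on a set $\Omega_t$, the union of the $\partial\Omega_t\times\{t\}$ is a $C^\infty$ hypersurface, and $U$ is $C^\infty$ in $(x,t)$ up to it. In $\Omega_t$ the equation becomes $\partial_tU=-\frac1a\mathcal M_U\mathcal T_UU$, where
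\begin{equation}\label{eq:1.3}
\mathcal M_Ug=-U\Delta g-a\nabla U\cdot\nabla g,\qquad
\mathcal T_U\phi(x)=\int_{\{U>0\}}k(x-z)U(z)^{a-1}\phi(z)\,dz .
\end{equation}
The diffusive part of the linearization is $\mathcal M_U\mathcal T_U$. It has order $2a$ in the interior, but only order $a$ along the boundary.

The method for treating this operator comes from Abels and Grubb \cite{AG}, who prove maximal regularity for $x$-dependent fractional Dirichlet problems. They freeze the operator at a point and magnify a neighborhood until the true operator is a small perturbation of the frozen one. This gives local operators that can be inverted exactly, and the local inverses are patched by a Neumann series for a large spectral parameter.

Three further tools are needed here. First, the frozen operator is degenerate, and we must prove its resolvent estimate. At each tangential frequency it is a Bernstein function of a Laguerre operator, and the latter is accretive in every Sobolev space. Second, the linearization contains a transport term along the boundary. Its order exceeds $a$, so it is not a perturbation. We remove it by a change of variables that costs derivatives, and therefore use the Nash--Moser theorem. Third, that theorem requires tame estimates, which we get by running the scheme of \cite{AG} in norms with a large weight on a low-order part.

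The main linear result is the following. The space $X^m(\Omega)$ is defined in \eqref{eq:2.1}, and Theorem~\ref{thm:5.2} gives a tame, time-dependent version.

\begin{thm}\label{thm:1.1}
Let $U$ be a smooth profile on $\Omega$, let $m\ge3$ be an integer, and let $I=(0,t_*)$ be bounded. For each $f\in L_2(I;\ol H^m(\Omega))$, the problem $\partial_t\phi+\mathcal M_U\mathcal T_U\phi=f$, $\phi|_{t=0}=0$, has exactly one solution
$\phi\in L_2(I;X^m(\Omega))\cap H^1(I;\ol H^m(\Omega))$.
\end{thm}

No boundary or compatibility conditions appear. The nonlinear results are:

\begin{thm}\label{thm:1.2}
Let $n\ge2$, $0<s<1$, and let $U_0$ be a smooth profile. Then there is $t_*>0$ such that \eqref{eq:1.1} with $u_0=U_0^a$ has a smooth solution on $[0,t_*]$.
\end{thm}

\begin{thm}\label{thm:1.3}
Let $n\ge2$, $0<s<1$, $R>0$. There are $k_0\in\mathbb N$ and $\eps_0,\omega>0$ with the following property. Let $U_0\in C^\infty(\ol B_{2R})$ satisfy $\|U_0-U_*\|_{C^{k_0}(\ol B_{2R})}\le\eps_0$, and let $u_0=(U_0)_+^a$, extended by zero, have the same mass as $(U_*)_+^a$. Then \eqref{eq:1.1} has a smooth solution on $[0,\infty)$. It is given by
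\[
(1+t)^{n\beta}\,u\big((1+t)^\beta(1+2c_*\psi)y,\,t\big)=\big((1+\psi)U_*(y)\big)^a,\quad y\in\ol B_R,
\]
and vanishes elsewhere, where $\psi=\psi(y,t)$ satisfies $\|\psi(\cdot,t)\|_{C^l(\ol B_R)}\le C_l(1+t)^{-\omega}$ for all $l$. In particular, $(1+t)^{-\beta}\partial\Omega_t\to\partial B_R$ in $C^\infty$.
\end{thm}

By a \emph{weak solution} we mean a distributional solution $0\le u\in L_\infty(0,t_*;L_1\cap L_2)$ of \eqref{eq:1.1} that is weakly continuous in $L_2$, has $\nabla p\in L_{2,\rm loc}(\R^n\times[0,t_*])$, and satisfies
\begin{equation}\label{eq:1.4}
E(u(t))+\int_0^t\!\!\int u|\nabla p|^2\le E(u_0)\quad\text{for all }t,\qquad E(f)=\tfrac12\|(-\Delta)^{-s/2}f\|_{L_2}^2 .
\end{equation}
The solutions constructed in \cite{CV11a} from bounded, compactly supported data are of this kind.

\begin{thm}\label{thm:1.4}
If \eqref{eq:1.1} has a smooth solution on $[0,t_*]$, then every weak solution with the same initial value coincides with it there.
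\end{thm}

Thus Theorems~\ref{thm:1.2} and \ref{thm:1.3} describe the free boundary of every weak solution with such data.

\begin{rem}
The constant $\omega$ and the integer $k_0$ are not optimized. We make no claim about rough or degenerate data, for which uniqueness and eventual smoothness of the free boundary are not settled here.
\end{rem}

Previous work on \eqref{eq:1.1} has mainly concerned weak solutions. Their H\"older continuity is due to Caffarelli, Soria and V\'azquez \cite{CSV13,CV16}, and a gradient flow theory to Lisini, Mainini and Segatti \cite{LMS18}. Convergence to \eqref{eq:1.2} was shown in \cite{CV11b}. For $n=1$, uniqueness is known from Biler, Karch and Monneau \cite{BKM10}, and rates of convergence from Carrillo, Huang, Santos and V\'azquez \cite{CHSV15}. Choi and Jeong \cite{CJ21} construct classical solutions in high-order Sobolev spaces on $\R^n$, and Duerinckx \cite{D16} and Serfaty \cite{S20} prove stability of solutions with Lipschitz velocity. These last three results exclude the behavior $u\sim\operatorname{dist}^a$, since $D^2p$ is then unbounded outside the support. The model $\partial_tu+(-\Delta)^su^m=0$, to which \cite{AG} is applied, is different: it has infinite speed of propagation, and the regularity results of Bonforte, Figalli and Ros-Oton \cite{BFR17} and Huo, Jin and Xiong \cite{HJX26} concern a fixed boundary. We know of no earlier smoothness result for the free boundary of \eqref{eq:1.1} in dimensions $n\ge2$, apart from explicit solutions.

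\medskip
\noindent{\it Plan of the paper:} Section 2 fixes notation and states the results that we quote. Section 3 analyzes the model operator, and Section 4 gives tame estimates for operators with $x$-dependent kernels. Maximal regularity is proved in Section 5. It is applied to \eqref{eq:1.1} in Section 6, and uniqueness is shown in Section 7.

\section{Prerequisites}

\subsection{Function spaces}

We work on a bounded smooth set $\Omega$ and on two model sets $\Sigma$, each with a weight $\delta$. On $\Omega$, $\delta$ is a fixed smooth profile. On $\Sigma=\R^n_+$ we take $\delta=x_n$, and on $\Sigma=\R^n$ we take $\delta=1$. Restriction and extension by zero are written $r^+$ and $e^+$. The space $\ol H^t$ consists of the restrictions of $H^t(\R^n)$ and has norm $\|\cdot\|_t$. The $C^l$-norm is written $|\cdot|_l$. For $t\ge0$ and integers $m\ge1$, let
\begin{equation}\label{eq:2.1}
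D^t=\{g\in\ol H^{t+1}\mid\delta g\in\ol H^{t+2}\},\qquad X^m=[\ol H^m,D^m]_a
\end{equation}
(complex interpolation). Rapidly decreasing smooth functions are dense in $D^m$, as is seen by truncation, inward translation and mollification.

Multiplication by cutoff functions and transfer by boundary-preserving charts are bounded on $\ol H^m$ and $D^m$, hence on $X^m$. We have $X^m\subset\ol H^{m+a}$, and compactly supported functions in $\ol H^{m+2}$ belong to $X^m$. We also use the standard inequalities
\begin{equation}\label{eq:2.2}
\int\delta^{a-1}|\phi|^2\le C\|\phi\|_1^2,\qquad\|bg\|_m\le C_m(|b|_0\|g\|_m+|b|_m\|g\|_0).
\end{equation}
For $I=(0,t_*)$ with $t_*\le\infty$, put
\[
\F^m=L_2(I;\ol H^m),\qquad\E^m=\{\phi\in L_2(I;X^m)\mid\partial_t\phi\in\F^m,\ \phi|_{t=0}=0\}.
\]

\subsection{Even pseudodifferential operators}

For $j=0,1$, let $\K_j$ be the Fr\'echet space of convolution operators with classical symbols $\sim\sum_{l\ge j}p_l(\xi)$, where $p_l$ is homogeneous of degree $2a-2-l$ and $p_l(-\xi)=(-1)^lp_l(\xi)$. We identify these operators with their kernels, which are smooth and rapidly decreasing away from $0$. Let $k_B$ be the kernel of $(1-\Delta)^{a-1}$, and let $\chi_0\in C_0^\infty(\R^n)$ be radial and equal to $1$ on $B_8$. Fourier transformation shows:
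\begin{itemize}
\item $G\mapsto\chi_0\,k(G\,\cdot)$ is a smooth map from the invertible matrices to $\K_0$;
\item $k_B\in\K_0$ and $k_B-\chi_0k\in\K_1$;
\item multiplication of the kernel by a coordinate function maps $\K_0$ continuously to $\K_1$.
\end{itemize}
If $P\in\K_j$, then $Q=P(1-\Delta)^{1-a}$ has order $-j$ and has the transmission property. By Boutet de Monvel's theorem \cite{B71,G96},
\begin{equation}\label{eq:2.3}
r^+Qe^+\colon\ol H^t(\R^n_+)\to\ol H^{t+j}(\R^n_+)\quad\text{is bounded for }t\ge0 .
\end{equation}
Likewise $r^+[x_n,Q]e^+$ gains $j+1$ derivatives.

Let $\kappa=(1+|\xi'|^2)^{1/2}$, and let $\Xi_\pm^\mu$ have the symbol $(\kappa\pm i\xi_n)^\mu$. These operators preserve support in $\ol\R^n_\pm$, respectively. The operator $\Xi_-^\mu$ induces isomorphisms $\ol H^t(\R^n_+)\to\ol H^{t-\mu}(\R^n_+)$, which we denote by the same letter \cite{G15}.

\subsection{Accretive operators and tame maps}

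Let $B$ be an invertible m-accretive operator in a Hilbert space $H$. We use three facts \cite{Ha06,K61}.
\begin{itemize}
\item $D(B^a)=[H,D(B)]_a$.
\item (von Neumann) If the numerical range of $B$ lies in $\{\re z\ge c\}$, then $\|g(B)\|\le\sup_{\re z\ge c}|g|$ for $g$ bounded and holomorphic on a larger half-plane.
\item (Heinz--Kato) If $\|S\|\le C_0$ and $\|BSB^{-1}\|\le C_0$, then $\|B^aSB^{-a}\|\le CC_0$ with $C$ depending only on $a$.
\end{itemize}

A map $\mathcal P$ between graded Fr\'echet spaces is \emph{tame} if it is continuous and locally satisfies $\|\mathcal P(\psi)\|_m\le C_m(1+\|\psi\|_{m+r})$ for all large $m$, with $r$ fixed. It is \emph{smooth tame} if all its derivatives are tame. We use the Nash--Moser theorem in Hamilton's form \cite[II.3.1.1 and III.1.1.1]{H82}.

\begin{thm}\label{thm:2.1}
Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Assume that each $D\mathcal P(\psi)$ is bijective and that $(\psi,g)\mapsto D\mathcal P(\psi)^{-1}g$ is tame. Then $\mathcal P$ is locally invertible.
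\end{thm}

The space $C^\infty(\ol\Omega)$ is tame, that is, a tame direct summand of a space of rapidly decreasing sequences in a Banach space. Hence so are the spaces of $L_2$- or $H^1$-functions of $t$ with values in it, graded by the regularity in the space variable. Nonlinear differential operators, compositions and flows of vector fields obey the usual tame (Moser) estimates \cite[II.2]{H82}.

\section{The model operator}

Let $M_0=-(x_n\Delta+a\partial_n)$ on $\Sigma=\R^n_+$, and $M_0=-\Delta$ on $\Sigma=\R^n$. Define
\[
M=M_0+\delta,\qquad T\phi=r^+(1-\Delta)^{a-1}(\delta^{a-1}e^+\phi),\qquad L=MT .
\]

\begin{thm}\label{thm:3.1}
Let $m\ge1$.

$1^\circ$ $M\colon D^m\to\ol H^m$ is an isomorphism, and $M$ is m-accretive for an equivalent Hilbert norm on $\ol H^m$. In particular, $\|\phi\|_{X^m}\simeq\|M^a\phi\|_m$.

$2^\circ$ $T\colon X^m\to D^m$ is bounded.

$3^\circ$ For $\gamma>0$ and $\lambda\ge0$, the map $\partial_t+\lambda+\gamma L\colon\E^m\to\F^m$ is bijective, and
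\[
\|\partial_t\phi\|_{\F^m}+\lambda\|\phi\|_{\F^m}+\gamma\|\phi\|_{L_2(I;X^m)}\le C_m\|(\partial_t+\lambda+\gamma L)\phi\|_{\F^m}.
\]
\end{thm}

On $\R^n$ this is clear, since $M=1-\Delta$ and $L=M^a$. On the half-space we first study
\[
M_1=-(y\partial_y^2+a\partial_y-y)\quad\text{on }\R_+ .
\]
By Laguerre's differential equation, the functions $\ell_j(y)=e^{-y}L_j^{(a-1)}(2y)$ satisfy $M_1\ell_j=(2j+a)\ell_j$. Their span consists of the polynomials times $e^{-y}$. It is dense in $\mathcal S(\ol\R_+)$, hence in $D^m(\R_+)$ and $\ol H^m(\R_+)$.

\begin{lem}\label{lem:3.2}
For $m\ge1$, $M_1\colon D^m(\R_+)\to\ol H^m(\R_+)$ is an isomorphism. There are $c_0>0$ and an equivalent scalar product on $\ol H^m(\R_+)$ with $\re(M_1\phi,\phi)\ge c_0(\phi,\phi)$.
\end{lem}

\begin{proof}
Let $\phi\in\mathcal S(\ol\R_+)$ and $f=M_1\phi$, and let a subscript $l$ denote the $l$-th derivative. Then
\begin{equation}\label{eq:3.1}
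f_l=-y\phi_l''-(a+l)\phi_l'+y\phi_l+l\phi_{l-1}.
\end{equation}
Integration by parts gives
\begin{align*}
\re\int y^{a-1}f\ol\phi&=\int y^a(|\phi'|^2+|\phi|^2)\ge c\Big(|\phi(0)|^2+\int y^{a-1}|\phi|^2\Big),\\
\re\int f_l\ol{\phi_l}&=\int y(|\phi_l'|^2+|\phi_l|^2)+\tfrac{a+l-1}2|\phi_l(0)|^2-\tfrac l2|\phi_{l-1}(0)|^2 .
\end{align*}
The first inequality uses $0<a<1$. In the second line the integral is at least $-2\re\int y\phi_l'\ol{\phi_l}=\|\phi_l\|_0^2$. For small $\sigma>0$ put
\[
(\phi,\phi)=\int y^{a-1}|\phi|^2+\sum_{l=0}^m\sigma^{l+1}\|\phi_l\|_0^2 .
\]
By \eqref{eq:2.2} this is equivalent to $\|\phi\|_m^2$. In $\re(f,\phi)$, the negative multiples of $|\phi(0)|^2$ are absorbed by the first line above. For $l\ge1$, the negative term $-\sigma^{l+2}\frac{l+1}2|\phi_l(0)|^2$ is absorbed by $\sigma^{l+1}\frac{a+l-1}2|\phi_l(0)|^2$. This proves accretivity, and hence $\|\phi\|_m\le C\|f\|_m$.

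Next, with $g=\phi_m$ and $b=a+m>1$,
\[
\|yg''+bg'-yg\|_0^2=\|yg''\|_0^2+b(b-1)\|g'\|_0^2+2\|yg'\|_0^2+\|yg\|_0^2+(b-2)\|g\|_0^2 .
\]
So $\phi_{m+1}$ and $y\phi_l$ for $m\le l\le m+2$ are bounded in $L_2$ by $C\|f\|_m$. By \eqref{eq:3.1} and downward induction, the same holds for $y\phi_l$ with $l<m$. Thus $\|\phi\|_{D^m}\le C\|M_1\phi\|_m$. The range of $M_1$ is therefore closed, and it contains all $\ell_j$.
\end{proof}

Regularity estimates of this type for degenerate differential operators go back to Bolley and Camus \cite{BC73}. The next identity is a classical spectral relation. Its analogue on the ball is in \cite{DKK17}.

\begin{lem}\label{lem:3.3}
After Fourier transformation in $x'$, $T$ multiplies $\ell_j(\kappa x_n)$ by $\kappa^{a-1}G(2j+a)$, where
\begin{equation}\label{eq:3.2}
G(z)=2^{a-1}\frac{\Gamma(\frac{z+a}2)}{\Gamma(\frac{z-a}2+1)}=\frac1{\Gamma(1-a)}\int_0^\infty\frac{e^{-z\tau}}{(\sinh\tau)^{a}}\,d\tau .
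\end{equation}
\end{lem}

\begin{proof}
Write $(1-\Delta)^{a-1}=\Xi_-^{a-1}\Xi_+^{a-1}$. The Fourier transform of $e^+x_n^{a-1}\ell_j(\kappa x_n)$ is
\[
\tfrac{\Gamma(j+a)}{j!}(i\xi_n-\kappa)^j(\kappa+i\xi_n)^{-j-a}.
\]
Comparing with the same formula for $a=1$, we see that $\Xi_+^{a-1}$ maps this function to
$\frac{\Gamma(j+a)}{j!}e^+e^{-\kappa x_n}L_j^{(0)}(2\kappa x_n)$. For small $\tau$ and $\vartheta=\kappa\frac{1+\tau}{1-\tau}$, we have the generating function
\[
\sum_j\tau^je^{-\kappa x_n}L_j^{(\alpha)}(2\kappa x_n)=(1-\tau)^{-\alpha-1}e^{-\vartheta x_n}.
\]
On the half-line, $\Xi_-^{a-1}$ multiplies $e^{-\vartheta x_n}$ by $(\kappa+\vartheta)^{a-1}=(2\kappa)^{a-1}(1-\tau)^{1-a}$. Hence it maps $e^{-\kappa x_n}L_j^{(0)}(2\kappa x_n)$ to $(2\kappa)^{a-1}\ell_j(\kappa x_n)$. The second expression in \eqref{eq:3.2} is Euler's Beta integral in the variable $e^{-2\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3.1}]
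Apply the Fourier transform in $x'$ and put $y=\kappa x_n$. Then $M$ becomes $\kappa M_1$, and $\|\phi\|_m^2$ is equivalent to the integral over $\xi'$ of $\kappa^{2m-1}$ times the squared $\ol H^m(\R_+)$-norm in $y$. So $1^\circ$ follows from Lemma~\ref{lem:3.2}.

By Lemma~\ref{lem:3.3} and density, $L$ becomes $\kappa^aF(M_1)$, where
\[
F(z)=zG(z)=\frac a{\Gamma(1-a)}\int_0^\infty(1-e^{-z\tau})\frac{\cosh\tau}{(\sinh\tau)^{1+a}}\,d\tau .
\]
This formula shows that $\re F(z)>0$ for $\re z>0$. By Stirling's formula, $F(z)/z^a\to1$ as $z\to\infty$ in that half-plane. Since $a<1$, it follows that on $\{\re z\ge c_0\}$ we have $|F(z)|\simeq|z|^a$ and $\sup|\arg F|<\pi/2$. Consequently,
\[
|\mu+\gamma\kappa^aF(z)|\ge c\,(|\mu|+\gamma\kappa^a|z|^a)\quad\text{for }\re\mu\ge0,\ \re z\ge c_0 .
\]
Von Neumann's inequality now gives $\|L\phi\|_m\simeq\|M^a\phi\|_m$, which together with $1^\circ$ proves $2^\circ$. It also shows that $\mu+\gamma L\colon X^m\to\ol H^m$ is bijective for $\re\mu\ge0$, with
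\[
|\mu|\|\phi\|_m+\gamma\|\phi\|_{X^m}\le C\|(\mu+\gamma L)\phi\|_m .
\]
The Laplace transform in $t$ and Plancherel's theorem yield $3^\circ$.
\end{proof}

Apply the interpolation inequality for Sobolev norms to $M^a(\chi\phi)$, where $\chi$ is a cutoff function. For $m\ge3$ and $\sigma>0$ we get
\begin{equation}\label{eq:3.3}
\|\chi\phi\|_{X^{m-1}}\le\sigma\|\phi\|_{X^m}+C_\sigma\|\phi\|_3 .
\end{equation}
By a partition of unity this also holds on $\Omega$, with $\chi=1$.

\section{Auxiliary results on $x$-dependent kernels}

For $P\in\K_j$, put $T_P\phi=r^+P(\delta^{a-1}e^+\phi)$.

\begin{lem}\label{lem:4.1}
For $m-j\ge1$, the map $P\mapsto T_P$ is continuous from $\K_j$ to $\mathcal L(X^{m-j},D^m)$.
\end{lem}

\begin{proof}
Only $\Sigma=\R^n_+$ needs a proof. For smooth, rapidly decreasing $\phi$, the function $g=\Xi_+^{a-1}(x_n^{a-1}e^+\phi)$ lies in $L_2$ and is supported in $\ol\R^n_+$. Moreover $T\phi=\Xi_-^{a-1}r^+g$. With $Q=P(1-\Delta)^{1-a}$ we obtain
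\[
T_P=\Xi_-^{a-1}\,(r^+Qe^+)\,\Xi_-^{1-a}\,T .
\]
Since $[x_n,\Xi_-^\mu]=\mu\Xi_-^{\mu-1}$, the operator $\Xi_-^\mu$ maps $D^t$ to $D^{t-\mu}$. By \eqref{eq:2.3} and the statement after it, $r^+Qe^+$ maps $D^t$ to $D^{t+j}$. So $T_P$ is bounded by Theorem~\ref{thm:3.1} $2^\circ$. Continuity in $P$ follows from the closed graph theorem.
\end{proof}

Now let $c(x,z)$ be a smooth $\K_j$-valued function on $\ol\Sigma\times\ol\Sigma$, supported in $B_4\times B_4$. Define
\[
T_c\phi(x)=\int_\Sigma c(x,z)(x-z)\,\delta(z)^{a-1}\phi(z)\,dz .
\]
We fix $r=2n+7$.

\begin{prop}\label{prop:4.2}
For $m-j\ge1$ there is a continuous seminorm on $\K_j$ such that, with the $C^l$-norms of $c$ in $(x,z)$ measured in this seminorm,
\begin{equation}\label{eq:4.1}
\|T_c\phi\|_{D^m}\le|c|_r\|\phi\|_{X^{m-j}}+|c|_{m+r}\|\phi\|_{X^1}.
\end{equation}
\end{prop}

\begin{proof}
Extend $c$ to $\R^{2n}$ by a Seeley extension operator and a cutoff. Let $\hat c(\eta,\zeta)\in\K_j$ be its Fourier transform in $(x,z)$. Then
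\[
T_c\phi=(2\pi)^{-2n}\iint e^{ix\cdot\eta}\,T_{\hat c(\eta,\zeta)}(e^{iz\cdot\zeta}\phi)\,d\eta\,d\zeta .
\]
Put $\varrho=1+|\eta|+|\zeta|$, and let $S$ be multiplication by either exponential. For $l\ge1$, give $\ol H^l$ the norm $(\|\cdot\|_l^2+\varrho^{2l-2}\|\cdot\|_1^2)^{1/2}$, where both terms are the equivalent norms of Theorem~\ref{thm:3.1}~$1^\circ$. Then $M$ is m-accretive for every $\varrho$.

Leibniz' rule and interpolation give $\|Sg\|_l\le C(\|g\|_l+\varrho^l\|g\|_0)$. Hence $S$ has norm at most $C\varrho$ in this space. In the same way,
\[
\|Sg\|_{D^l}+\varrho^{l-1}\|Sg\|_{D^1}\le C\varrho^3(\|g\|_{D^l}+\varrho^{l-1}\|g\|_{D^1}).
\]
By the Heinz--Kato inequality, the last estimate also holds with $X$ in place of $D$.

We now apply Lemma~\ref{lem:4.1} at the levels $m$ and $1$, using $\K_j\subset\K_0$ for the latter. The $D^m$-norm of the integrand is then at most
\[
C\varrho^6\,|\hat c(\eta,\zeta)|\,(\|\phi\|_{X^{m-j}}+\varrho^{m-1}\|\phi\|_{X^1}).
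\]
Since $|\hat c(\eta,\zeta)|\le C\varrho^{-l}|c|_l$ for all $l$, integration gives \eqref{eq:4.1}.
\end{proof}

We turn to operators on a fixed set $\Omega$.

\begin{hypo}\label{hypo:4.3}
The data $\mathbf d=(\Theta,\rho,h)$ consist of $\Theta\in C^\infty(\ol\Omega;\R^n)$ and real $\rho,h\in C^\infty(\ol\Omega)$ with $\rho|_{\partial\Omega}=0$. For some constant $K$,
\[
|\Theta(y)-\Theta(z)|\ge|y-z|/K,\qquad\rho\ge\delta/K,\qquad h\ge1/K,\qquad|\mathbf d|_{r+4}\le K .
\]
\end{hypo}

Then $U=\rho\circ\Theta^{-1}$ is a smooth profile on $\Theta(\Omega)$. With $J=|\det D\Theta|$ we put
\begin{equation}\label{eq:4.2}
\begin{split}
\mathbf Mg&=h^{-1}\big(\mathcal M_U(g\circ\Theta^{-1})\big)\circ\Theta,\qquad A=\mathbf M\mathbf T,\\
\mathbf T\phi(y)&=\int_\Omega k(\Theta(y)-\Theta(z))\,(\rho^{a-1}Jh\phi)(z)\,dz .
\end{split}
\end{equation}
Thus $A$ is the operator $\mathcal M_U\mathcal T_U$, pulled back by $\Theta$ and conjugated by $h$. We write $N_m=1+|\mathbf d|_{m+r+1}$. Constants may depend on $n,a,\Omega,m,K$, but not on $N_m$.

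\begin{cor}\label{cor:4.4}
For $m\ge1$,
\[
\|\mathbf T\phi\|_{D^m}\le C(\|\phi\|_{X^m}+N_m\|\phi\|_{X^1}),\qquad\|\mathbf Mg\|_m\le C(\|g\|_{D^m}+N_m\|g\|_{D^1}).
\]
The operator $A\in\mathcal L(X^3,\ol H^3)$ depends continuously on $\mathbf d$ in the norm $|\cdot|_{r+4}$. The map $(\mathbf d,\phi)\mapsto\mathbf T\phi\in C^\infty(\ol\Omega)$ is smooth tame.
\end{cor}

\begin{proof}
The operator $\mathbf M$ has the form $\delta\sum g_{jl}\partial_j\partial_l+\sum g_j\partial_j$, so its estimate follows from \eqref{eq:2.2}.

Split the kernel of $\mathbf T$ by a partition of unity on $\ol\Omega\times\ol\Omega$. Away from the diagonal it is $\delta(z)^{a-1}$ times a smooth function, and \eqref{eq:2.2} applies. Near the diagonal, in a small chart, we have
\[
\Theta(x)-\Theta(z)=G(x,z)(x-z),\qquad G(x,z)=\int_0^1D\Theta(z+\tau(x-z))\,d\tau ,
\]
with $G$ invertible. The corresponding piece is $T_c$ with $c=b(x,z)\,\chi_0\,k(G(x,z)\,\cdot)$. Here $b$ is a cutoff function times a smooth function of $\rho/\delta$, $J$ and $h$.

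The Moser estimates give $|c|_l\le C(1+|\mathbf d|_{l+1})$ in \emph{every} seminorm of $\K_0$. The derivatives of $c$ with respect to $\mathbf d$ satisfy the corresponding multilinear estimates. Since $T_c\phi$ is bilinear in $(c,\phi)$, all assertions follow from Proposition~\ref{prop:4.2}.
\end{proof}

\section{Maximal regularity for the linearized operator}

\begin{hypo}\label{hypo:5.1}
For $t\in\ol I$, the data $\mathbf d(t)$ satisfy Hypothesis~\ref{hypo:4.3} with a fixed $K$. They are bounded and continuous in $t$ with values in $C^\infty$, and $|\mathbf d(t)-\mathbf d(t')|_1\le K|t-t'|^{1/2}$. Moreover,
\[
Z(t)\phi=c(t)\phi+\mathbf l_t(\phi),
\]
where $c$ is bounded and continuous in $t$ with values in $C^\infty(\ol\Omega)$, $|c(t)|_3\le K$, and $\mathbf l_t$ is a functional on $\ol H^1$ of norm at most $K$, continuous in $t$.
\end{hypo}

From now on, $N_m=1+\sup_t(|\mathbf d(t)|_{m+r+1}+|c(t)|_m)$.

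\begin{thm}\label{thm:5.2}
Let $I=(0,t_*)$ with $t_*\le\infty$, and assume Hypothesis~\ref{hypo:5.1}. For each $m\ge3$ there are $\lambda_m$ and $C$, depending only on $n,a,\Omega,m,K$, such that
$\partial_t+\lambda_m+A(t)+Z(t)\colon\E^m\to\F^m$ is bijective, and the preimage $\phi$ of $f$ satisfies
\begin{equation}\label{eq:5.1}
\|\phi\|_{\E^m}\le C(\|f\|_{\F^m}+N_m\|f\|_{\F^3}).
\end{equation}
\end{thm}

\begin{proof}
Let $\eps>0$ be small; it is fixed in Step 2. Put $\Lambda=N_m/\eps$. We use the norms
\[
\|g\|_{m,\Lambda}=\|g\|_m+\Lambda\|g\|_3,\qquad\|\phi\|_{X^m,\Lambda}=\|\phi\|_{X^m}+\Lambda\|\phi\|_{X^3},
\]
and the corresponding norms on $\F^m$ and $\E^m$. An estimate that holds at both levels $m$ and $3$ holds in these norms, uniformly in $\Lambda$. This applies to Theorem~\ref{thm:3.1} $3^\circ$, to cutoffs, and to changes of charts.

\medskip\noindent\emph{Step 1 (Freezing and scaling).}
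Let $t_0\in\ol I$ and $y_0\in\partial\Omega$. Choose a boundary chart $Y_0$ with $Y_0(0)=y_0$ such that $O=D(\Theta(t_0)\circ Y_0)(0)$ is orthogonal. This is possible by the QR decomposition, because upper triangular matrices with positive diagonal preserve $\R^n_+$. Use the magnified chart $Y(x)=Y_0(\eps x)$ on $B_4\cap\ol\Sigma$, with $\Sigma=\R^n_+$.

If instead $\delta(y_0)\ge c\eps$, use $\Sigma=\R^n$, $O=\mathrm{Id}$ and $Y(x)=y_0+\eps^2D\Theta(y_0,t_0)^{-1}x$. In both cases we consider the time window $|t-t_0|\le\eps^4$.

In the first case, $\eps^{-1}\rho\circ Y=b_0x_n(1+O(\eps))$, where $b_0$ is the value of $|\nabla U|$ at the chosen point. In the second case, $\rho\circ Y=\rho(y_0,t_0)(1+O(\eps))$. Since $k$ is homogeneous and rotation invariant, we can take out constant factors and write $A=\gamma\hat M\hat T$. Here $\hat M$ and $\hat T$ are constant multiples of $\mathbf M$ and $\mathbf T$, and $\gamma=(b_0/\eps)^a$, respectively $\gamma=(\rho(y_0,t_0)/\eps^4)^a$. In the chart,
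\[
\hat M=M_0+\delta\sum g_{jl}\partial_j\partial_l+\sum g_j\partial_j ,
\]
and $\hat T$ has the kernel $\hat c(x,z)(x-z)\,\delta(z)^{a-1}$ with $\hat c=b\,\chi_0k(G\,\cdot)$. Each derivative in the magnified variables produces a factor $O(\eps)$. Therefore
\begin{equation}\label{eq:5.2}
|g|_3+|b-1|_{3+r}+|G-O|_{3+r}\le C\eps,\qquad|g|_m+|b|_{m+r}+|G|_{m+r}\le CN_m ,
\end{equation}
with $C$ independent of $\eps$.

\medskip\noindent\emph{Step 2 (Local operators).}
Label the point $(y_0,t_0)$ by $i$. Let $\theta\in C_0^\infty(B_2)$ be equal to $1$ on $B_1$. On $\Sigma$ define
\begin{gather*}
M_i=M+\theta(\hat M-M_0),\qquad T_i=T+T_{c_i},\qquad A_i=\gamma M_iT_i,\\
c_i=\theta(x)\theta(z)(\hat c-\chi_0k).
\end{gather*}
Outside the time window we keep the coefficients equal to their values at its nearest endpoint. By \eqref{eq:5.2}, \eqref{eq:2.2}, Proposition~\ref{prop:4.2} and Theorem~\ref{thm:3.1} $2^\circ$,
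\[
\|(M_iT_i-L)\phi\|_m\le C(\eps\|\phi\|_{X^m}+N_m\|\phi\|_{X^1}),\qquad\|(M_iT_i-L)\phi\|_3\le C\eps\|\phi\|_{X^3}.
\]
The choice of $\Lambda$ turns this into
\[
\|(M_iT_i-L)\phi\|_{m,\Lambda}\le C\eps\|\phi\|_{X^m,\Lambda},
\]
with $C$ independent of $\eps$ and $N_m$.

We now fix $\eps=\eps(n,a,\Omega,m,K)$ so small that Theorem~\ref{thm:3.1} $3^\circ$ and a Neumann series apply. Then, for all $\lambda\ge1$, the operator $\partial_t+\lambda+A_i\colon\E^m\to\F^m$ on $\Sigma$ has an inverse $R_i$, and $\phi=R_if$ satisfies
\begin{equation}\label{eq:5.3}
\|\phi\|_{\E^m,\Lambda}+\lambda\|\phi\|_{\F^m,\Lambda}\le C\|f\|_{\F^m,\Lambda}.
\end{equation}
In the rest of the proof constants may depend on $\eps$.

\medskip\noindent\emph{Step 3 (Commutators).}
Let $\chi\in C_0^\infty(B_{1/2})$, and let $t$ be in the time window. We use $Y$ to identify functions supported in the chart. Let $\mathcal C$ be either $A\chi-\chi A_i$, which maps functions on $\Sigma$ to functions on $\Omega$, or $A_i\chi-\chi A$, which maps in the opposite direction. We claim that for every $\sigma>0$,
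\begin{equation}\label{eq:5.4}
\|\mathcal C\phi\|_{m,\Lambda}\le\sigma\|\phi\|_{X^m,\Lambda}+C_\sigma\|\phi\|_{m,\Lambda}.
\end{equation}

Since $M_i=\hat M+\delta$ on $B_1$, we have
\[
\gamma^{-1}(A\chi-\chi A_i)=\hat MS+([\hat M,\chi]-\delta\chi)T_i,\qquad S=\hat T\chi-\chi T_i .
\]
On $B_1\times B_1$, the kernel of $S$ with respect to $\delta(z)^{a-1}dz$ is
\[
(\chi(z)-\chi(x))\,\hat c(x,z)(x-z)+\chi(x)(\chi_0k-k_B)(x-z).
\]
Writing $\chi(z)-\chi(x)=\sum_l(x_l-z_l)\chi_l(x,z)$, we see that it is $\K_1$-valued. If $x$ or $z$ lies outside $B_{3/4}$, the kernel of $S$ is smooth and rapidly decreasing. Hence Proposition~\ref{prop:4.2} with $j=1$, together with \eqref{eq:2.2}, gives
\[
\|S\phi\|_{D^m}\le C(\|\theta\phi\|_{X^{m-1}}+N_m\|\phi\|_3),\qquad\|S\phi\|_{D^1}\le C\|\phi\|_3 .
\]
In the same way, with $j=0$, the function $T_i\phi$ satisfies these bounds near $\operatorname{supp}\chi$, with $D^{m-1}$ in place of $D^m$.

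The operator $[\hat M,\chi]-\delta\chi$ is of first order and has compactly supported coefficients. Its first-order coefficients are divisible by $\delta$, so it maps $D^{m-1}$ to $\ol H^m$, with a tame bound by \eqref{eq:2.2}. Using Corollary~\ref{cor:4.4} for $\hat M$ and then \eqref{eq:3.3}, we obtain
\[
\|\mathcal C\phi\|_m\le\sigma\|\phi\|_{X^m}+C_\sigma N_m\|\phi\|_3 .
\]
Adding $\Lambda$ times the same estimate for $m=3$, where $N_3\le C$, gives \eqref{eq:5.4}.

For the other commutator we write
\[
\gamma^{-1}(A_i\chi-\chi A)=M_i(T_i\chi-\chi\hat T)+([\hat M,\chi]+\delta\chi)\hat T .
\]
The kernel of $T_i\chi-\chi\hat T$ has the same structure as that of $S$, so the same argument applies.

\medskip\noindent\emph{Step 4 (Patching).}
Cover $\ol\Omega\times\ol I$ by products of sets $Y_i(B_{1/4}\cap\ol\Sigma)$ with time windows. Choose a subordinate partition of unity $\chi_i(y,t)$. Choose also functions $\chi_i'$ that equal $1$ on $\operatorname{supp}\chi_i$ and are supported in $Y_i(B_{1/2}\cap\ol\Sigma)$ times the window. This can be done with a bounded number of windows meeting each unit time interval, and with bounds on the cutoffs that depend only on $\Omega,K,\eps$. Put
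\[
\mathcal R=\sum_i\chi_i'R_i\chi_i,\qquad\mathcal A=\partial_t+\lambda+A+Z .
\]
Then
\begin{align*}
\mathcal A\mathcal R&=1+\sum_i\big(\partial_t\chi_i'+Z\chi_i'+A\chi_i'-\chi_i'A_i\big)R_i\chi_i,\\
\mathcal R\mathcal A&=1+\sum_i\chi_i'R_i\big(-\partial_t\chi_i+\chi_iZ+\chi_iA-A_i\chi_i\big).
\end{align*}
The operator $Z$ is bounded in the norm $\|\cdot\|_{m,\Lambda}$, uniformly in $\Lambda$, by \eqref{eq:2.2}. By \eqref{eq:5.3}, \eqref{eq:5.4} and the bounded overlap in time, both sums have norm at most $C\sigma+C_\sigma/\lambda$. The first is measured on $\F^m$, and the second on $\E^m$ with the norm on the left of \eqref{eq:5.3}. Choose first $\sigma$ and then $\lambda=\lambda_m$ so that these norms are at most $\frac12$. Then $\mathcal A$ is bijective and $\|\mathcal A^{-1}f\|_{\E^m,\Lambda}\le C\|f\|_{\F^m,\Lambda}$, which implies \eqref{eq:5.1}.
\end{proof}

If $I$ is bounded, multiplication by $e^{\lambda_mt}$ removes $\lambda_m$. So $\partial_t+A+Z\colon\E^m\to\F^m$ is bijective and satisfies \eqref{eq:5.1}, with $C$ depending also on $t_*$. The case $\mathbf d=(\mathrm{id},U,1)$, $Z=0$, is Theorem~\ref{thm:1.1}.

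\section{Applications to the nonlinear equation}

\subsection{Reduction to a fixed domain}

To treat Theorems~\ref{thm:1.2} and \ref{thm:1.3} together, we consider
\begin{equation}\label{eq:6.1}
\partial_tu=\dv(u\nabla q),\qquad q=k*u+\tfrac\vartheta2|x|^2 .
\end{equation}
For $\vartheta=0$ this is \eqref{eq:1.1}. For $\vartheta=\beta$ it is \eqref{eq:1.1} written for $(1+t)^{n\beta}u$ in the variables $x/(1+t)^\beta$ and $\log(1+t)$. In the latter case $(U_*)_+^a$ is stationary, and its potential $q$ is constant on $B_R$ \cite{CV11b,BIK15}.

For $u=U^a$, equation \eqref{eq:6.1} reads
\[
\partial_tU=\mathcal Q:=\nabla U\cdot\nabla q+\tfrac1aU\Delta q\quad\text{in }\{U>0\}.
\]
A smooth solution of this equation solves \eqref{eq:6.1} in distributions, because $u$ and $u\nabla q$ vanish on the free boundary.

Fix a smooth profile $V$ on $\Omega$. For small real $\psi\in C^\infty(\ol\Omega)$, put
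\[
\Theta=y-\psi\nabla V,\qquad\rho=(1+\psi)V,\qquad U=\rho\circ\Theta^{-1},\qquad h=V+\nabla V\cdot(\nabla U)\circ\Theta .
\]
For $\psi=0$ we have $h=V+|\nabla V|^2>0$ on $\ol\Omega$. So Hypothesis~\ref{hypo:4.3} holds when $|\psi|_{r+5}$ is small. If $\psi$ depends on a parameter and has derivative $\phi$, differentiation of $U\circ\Theta=\rho$ gives
\begin{equation}\label{eq:6.2}
\dot U\circ\Theta=h\phi .
\end{equation}
Hence \eqref{eq:6.1} is equivalent to
\begin{equation}\label{eq:6.3}
\partial_t\psi=\N(\psi):=h^{-1}\mathcal Q\circ\Theta .
\end{equation}

\begin{lem}\label{lem:6.1}
The map $\N$ is smooth tame near $0$ in $C^\infty(\ol\Omega)$, and
\[
D\N(\psi)\phi=-A\phi+w\cdot\nabla\phi-c\phi .
\]
Here $A$ is given by \eqref{eq:4.2}, $w$ and $c$ are smooth tame functions of $\psi$, and $w$ is tangent to $\partial\Omega$. If $V=U_*$ and $\vartheta=\beta$, then $\N$, $w$ and $c$ vanish at $\psi=0$.
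\end{lem}

\begin{proof}
We have $(k*U^a)\circ\Theta=\mathbf T(\rho/h)$. So $q\circ\Theta$ is a smooth tame function of $\psi$ by Corollary~\ref{cor:4.4}, and then so is $\N$.

The variation of $U^a$ in $L_1(\R^n)$ is $aU^{a-1}\dot U$, extended by zero. Hence $\dot q=a\mathcal T_U\dot U$ in $\{U>0\}$, and
\[
\dot{\mathcal Q}=-\mathcal M_U\mathcal T_U\dot U+\nabla q\cdot\nabla\dot U+\tfrac1a\dot U\Delta q .
\]
Moreover,
\begin{align*}
h\dot\N&=\dot{\mathcal Q}\circ\Theta-\phi\,\nabla V\cdot(\nabla\mathcal Q)\circ\Theta-\N\dot h,\\
\dot h&=\nabla V\cdot(\nabla\dot U)\circ\Theta-\phi\,\nabla V\cdot(D^2U\circ\Theta)\nabla V .
\end{align*}
In view of \eqref{eq:6.2}, this is the asserted formula, with
\[
w=(D\Theta)^{-1}W,\qquad W=(\nabla q)\circ\Theta-\N\nabla V .
\]
On $\partial\Omega$ we have $V=\rho=0$, and therefore
\[
w\cdot\nabla\rho=W\cdot(\nabla U)\circ\Theta=\mathcal Q\circ\Theta-\N h=0 .
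\]
Thus $w$ is tangent. The last assertion holds because $q$ is constant in that case.
\end{proof}

We use two settings.
\begin{itemize}
\item[(L)] $V=U_0$, $\vartheta=0$, $I=(0,1)$, $\omega=0$ and $\mu=0$.
\item[(G)] $V=U_*$ on $\Omega=B_R$, $\vartheta=\beta$, $I=\R_+$, $0<\omega<1$, and $\mu(\psi)=\int U^a-\int V^a$.
\end{itemize}
We regard $\mu(\psi)$ as a constant function on $\Omega$. It vanishes along the solutions we want, and serves only to remove a neutral mode. Let
\[
\mathcal F=\bigcap_me^{-\omega t}H^1(I;\ol H^m),\qquad\mathcal G=\bigcap_me^{-\omega t}\F^m,
\]
and define
\[
\mathcal P(\psi)=\big(\partial_t\psi-\N(\psi)+\mu(\psi),\ \psi|_{t=0}\big).
\]
Elements of $\mathcal F$ are bounded and $\frac12$-H\"older continuous in $t$, and in (G) we have $\N(0)=\mu(0)=0$. So by Lemma~\ref{lem:6.1}, $\mathcal P$ is a smooth tame map from a neighborhood of $0$ in $\mathcal F$ to $\mathcal G\times C^\infty(\ol\Omega)$.

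Consider the equation $D\mathcal P(\psi)\phi=(g,\phi_0)$. Subtracting $e^{-t}\phi_0$ from $\phi$, we may assume $\phi_0=0$. Let $\Phi_t$ be the flow of $-w$ with $\Phi_0=\mathrm{id}$. It consists of diffeomorphisms of $\ol\Omega$, because $w$ is tangent to the boundary. Since $\int_I|w|_l\,dt$ is bounded tamely in terms of $\psi$, so are $\sup_t|\Phi_t^{\pm1}|_l$. In (G), $\Phi_t$ is moreover uniformly close to the identity when $\psi$ is small.

The function $\tilde\phi=\phi\circ\Phi$ must solve
\begin{equation}\label{eq:6.4}
(\partial_t+A(t)+Z(t))\tilde\phi=g\circ\Phi,\qquad\tilde\phi|_{t=0}=0 .
\end{equation}
Now $A(t)$ belongs to the data $(\Theta,\rho,h)\circ\Phi_t$, and $Z(t)\tilde\phi=(c\circ\Phi)\tilde\phi+D\mu(\psi)\phi$. For $\psi$ in a ball of a fixed norm of $\mathcal F$, Hypothesis~\ref{hypo:5.1} holds with a fixed $K$, and $N_m$ is bounded tamely in terms of $\psi$.

Suppose that for all $\psi$ in such a ball and all $m\ge3$,
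\begin{equation}\label{eq:6.5}
\partial_t-\omega+A+Z\colon\E^m\to\F^m\ \text{ is bijective and satisfies \eqref{eq:5.1}.}
\end{equation}
Then $D\mathcal P(\psi)$ is bijective, and its inverse satisfies tame estimates. The inverse is continuous in $(\psi,g,\phi_0)$ by the identity
\[
D\mathcal P(\psi')^{-1}-D\mathcal P(\psi)^{-1}=D\mathcal P(\psi')^{-1}\big(D\mathcal P(\psi)-D\mathcal P(\psi')\big)D\mathcal P(\psi)^{-1}.
\]
By Theorem~\ref{thm:2.1}, the range of $\mathcal P$ then contains a neighborhood of $\mathcal P(0)$.

\subsection{Local existence}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
In (L), \eqref{eq:6.5} holds by the remark after the proof of Theorem~\ref{thm:5.2}. We have $\mathcal P(0)=(-\N(0),0)$. As $t_*\to0$, the pair $(-1_{(t_*,1)}\N(0),0)$ converges to $\mathcal P(0)$ in $\mathcal G\times C^\infty(\ol\Omega)$. So for small $t_*$ it equals $\mathcal P(\psi)$ for some $\psi$. This $\psi$ solves \eqref{eq:6.3} on $[0,t_*]$ with $\psi|_{t=0}=0$. Differentiating \eqref{eq:6.3} repeatedly shows that $\psi\in C^\infty(\ol\Omega\times[0,t_*])$.
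\end{proof}

\subsection{Solutions near the Barenblatt profile}

Let $B$ be the operator $A+Z$ at $\psi=0$ in (G). Thus
\[
B\phi=h^{-1}\mathcal M_V\mathcal T_V(h\phi)+\mathbf l(\phi),\qquad\mathbf l(\phi)=a\int_\Omega V^{a-1}h\phi .
\]

\begin{lem}\label{lem:6.2}
There are $\omega\in(0,1)$ and $C$ such that, on $I=\R_+$, the map $\partial_t+\lambda-\omega+B\colon\E^3\to\F^3$ is bijective for all $\lambda\ge0$, with inverse of norm at most $C$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:5.2}, the operator $B+\lambda_3$ with domain $X^3$ has maximal regularity on $\R_+$ in $\ol H^3$. Hence $-B$ generates an analytic semigroup \cite[Proposition 3.5.2]{PS16}. Its resolvent is compact, since $X^3\subset\ol H^{3+a}$.

We show that all eigenvalues are positive. Let $B\phi=\nu\phi$ with $\phi\ne0$, and put $g=\mathcal T_V(h\phi)\in D^3$. Since $V^{a-1}\mathcal M_Vg=-\dv(V^a\nabla g)$ has integral zero, applying $\mathbf l$ gives $\mathbf l(1)\mathbf l(\phi)=\nu\,\mathbf l(\phi)$. So either $\nu=\mathbf l(1)>0$, or $\mathbf l(\phi)=0$. In the second case $\mathcal M_Vg=\nu h\phi$, and therefore
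\[
\int_\Omega V^a|\nabla g|^2=\nu\int_\Omega V^{a-1}h\phi\,\ol g=2\nu E(e^+V^{a-1}h\phi).
\]
The energy on the right is positive, so $\nu\ge0$. If $\nu=0$, then $g$ is constant. The energy is then a multiple of $\mathbf l(\phi)=0$, which is a contradiction.

Choose $\omega\in(0,1)$ below the smallest eigenvalue. Then
\[
(1+|z|)\|\phi\|_3+\|\phi\|_{X^3}\le C\|(z+B)\phi\|_3\quad\text{for }\re z\ge-\omega ,
\]
and $z+B$ is bijective for these $z$. The lemma follows by the Laplace transform and Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.3}]
We verify \eqref{eq:6.5} in (G), with $\omega$ from Lemma~\ref{lem:6.2}. Put $\mathcal A_\lambda=\partial_t+\lambda-\omega+A+Z$. If $\psi$ is small in a fixed norm of $\mathcal F$, then $A(t)+Z(t)-B$ is small in $\mathcal L(X^3,\ol H^3)$, uniformly in $t$, by Corollary~\ref{cor:4.4} and Lemma~\ref{lem:6.1}. So Lemma~\ref{lem:6.2} and a Neumann series give
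\[
\|\phi\|_{\E^3}\le C\|\mathcal A_\lambda\phi\|_{\F^3}\quad\text{for all }\lambda\ge0 .
\]
The required smallness does not depend on $m$.

Let $m\ge3$, $0\le\lambda\le\lambda_m+\omega$, $\phi\in\E^m$ and $f=\mathcal A_\lambda\phi$. Theorem~\ref{thm:5.2}, applied to the right-hand side $f+(\lambda_m+\omega-\lambda)\phi$, gives
\[
\|\phi\|_{\E^m}\le C\big(\|f\|_{\F^m}+\|\phi\|_{\F^m}+N_m\|f\|_{\F^3}\big).
\]
Since $X^m\subset\ol H^{m+a}$, we have $\|\phi\|_m\le\sigma\|\phi\|_{X^m}+C_\sigma\|\phi\|_3$, so the middle term can be absorbed. Thus \eqref{eq:5.1} holds for all these $\lambda$. The operator $\mathcal A_{\lambda_m+\omega}$ is bijective, so $\mathcal A_0$ is bijective by the method of continuity. This proves \eqref{eq:6.5}.

We have $\mathcal P(0)=0$. Hence there is $k_0$ such that $\mathcal P(\psi)=(0,\psi_0)$ has a solution $\psi\in\mathcal F$ for every smooth $\psi_0$ with $|\psi_0|_{k_0}$ small. If $U_0$ is as in the theorem, the equation
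\[
U_0(y-\psi_0\nabla V(y))=(1+\psi_0)V(y)
\]
determines such a $\psi_0$ by the implicit function theorem, since $V+|\nabla V|^2>0$. The mass condition means that $\mu(\psi_0)=0$.

By \eqref{eq:6.2},
\[
D\mu(\psi)\N(\psi)=a\int U^{a-1}\mathcal Q=\int\dv(u\nabla q)=0 .
\]
Consequently $\frac d{dt}\mu(\psi)=-\mu(\psi)\,D\mu(\psi)1$, and $\mu(\psi)$ vanishes identically. So $\psi$ solves \eqref{eq:6.3} on $\R_+$. It is smooth in $t$ as before, and $|\psi(t)|_l\le C_le^{-\omega t}$ for all $l$. Since $\Theta=(1+2c_*\psi)y$, the theorem follows on returning to the original variables.
\end{proof}

\section{Uniqueness among weak solutions}

We use the modulated energy of \cite{D16,S20}. The velocity $-\nabla p$ of a smooth solution is not Lipschitz outside the support. We therefore replace it by a smooth extension and add a nonnegative term to the energy. A term of this kind is familiar from the obstacle problem for equilibrium measures.

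Let $u=U^a$ be a smooth solution on $[0,t_*]$. By Corollary~\ref{cor:4.4}, its pressure $p$ is smooth on the closure of $\{u>0\}$. For a smooth, compactly supported vector field $X$, put
\[
\mathcal C_Xf=X\cdot\nabla k*f-k*\dv(Xf).
\]
Split $\nabla(-\Delta)^{-s}$ into a part supported in $|\xi|\ge1$ and a part supported in $|\xi|\le2$. The commutator of the first part with $X$ is a pseudodifferential operator of order $-2s=2a-2$. The symbol of the second part is bounded by $C|\xi|^{-s}$. Hence $\mathcal C_X$ maps compactly supported $C^a$-functions to $C^{2-a}_{\rm loc}$, and
\begin{equation}\label{eq:7.1}
\Big|\int f\,X\cdot\nabla k*f\Big|=\tfrac12\Big|\int f\,\mathcal C_Xf\Big|\le CE(f).
\end{equation}
By mollification, this inequality holds for $f\in L_1\cap L_2$ with $\nabla k*f\in L_{2,\rm loc}$.

\begin{lem}\label{lem:7.1}
There is $\bar p\in C_0^\infty(\R^n\times[0,t_*])$ with $\bar p=p$ on $\{u>0\}$ such that $\zeta=p-\bar p$ and $v=-\nabla\bar p$ satisfy
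\[
\zeta\ge0,\qquad|\partial_t\zeta+v\cdot\nabla\zeta|\le C\zeta .
\]
\end{lem}

\begin{proof}
Let $\bar p$ at first be any smooth, compactly supported extension, and let $d=\operatorname{dist}(x,\Omega_t)$. All estimates below are uniform in $t$. A function in $C^{2-a}$ that vanishes on $\Omega_t$ is $O(d^{2-a})$, and its gradient is $O(d^{1-a})$. Since $u\in C^a$, this applies to $\zeta$.

It also applies to $X\cdot\nabla\zeta$ when $X$ is tangent to $\partial\Omega_t$. Indeed, $X\cdot\nabla U/U$ is then smooth, so $\dv(Xu)\in C^a$, and $X\cdot\nabla p=\mathcal C_Xu+k*\dv(Xu)$. In normal coordinates outside $\Omega_t$ we therefore have
\[
\partial_d^2\zeta=\Delta\zeta+O(d^{1-a})=\Delta p+O(1).
\]
Away from the origin, $\Delta k$ is a positive multiple of $|x|^{-n-2a}$. Also $u\ge cd^a$ on a ball whose radius and distance from $x$ are comparable to $d$. Hence $\Delta p\ge cd^{-a}$ for small $d>0$. Integrating twice gives $\zeta\ge cd^{2-a}$ for $0\le d\le d_0$, with some $d_0>0$.

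Now subtract from $\bar p$ a large multiple of a nonnegative cutoff function that vanishes for $d\le d_0/2$ and equals $1$ on $\operatorname{supp}\bar p\cap\{d\ge d_0\}$. Since $p>0$, we then have $\zeta\ge cd^{2-a}$ on every bounded set.

Finally, $\partial_tu=-\dv(uv)$ gives $\partial_tp+v\cdot\nabla p=\mathcal C_vu$. So $\partial_t\zeta+v\cdot\nabla\zeta$ belongs to $C^{2-a}_{\rm loc}$ and vanishes on $\Omega_t$. It is thus $O(d^{2-a})$ on bounded sets. For large $|x|$ we have $\zeta=p$, $v=0$ and $|\partial_tp|\le Cp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.4}]
Let $\tilde u$ be a weak solution with the same initial value. Put $\tilde v=-\nabla k*\tilde u$ and $f=\tilde u-u$. Since $\zeta u=0$,
\[
\mathcal H:=E(\tilde u)-E(u)-\int\bar pf=E(f)+\int\zeta\tilde u\ \ge0,\qquad\mathcal H(0)=0 .
\]
Use \eqref{eq:1.4} for $\tilde u$, the corresponding equality for $u$, and $\bar p$ as a test function in both equations. This gives
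\[
\mathcal H(t)\le\int_0^t\!\!\int\Big(-\tilde u|\tilde v-v|^2-\tilde u(\tilde v-v)\cdot v-f\,\partial_t\bar p\Big).
\]
We have $\tilde v-v=-\nabla k*f-\nabla\zeta$ and $\partial_t\bar p=-k*\dv(uv)-\partial_t\zeta$. Moreover $u\,\partial_t\zeta=0$. Therefore
\[
\mathcal H(t)\le\int_0^t\!\!\int\Big(f\,v\cdot\nabla k*f+\tilde u\,(\partial_t\zeta+v\cdot\nabla\zeta)\Big)\le C\int_0^t\mathcal H ,
\]
by \eqref{eq:7.1} and Lemma~\ref{lem:7.1}. Gronwall's lemma gives $\mathcal H=0$, so $\tilde u=u$.
\end{proof}

\end{document}
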